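\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Def}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\hF}{\widehat{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Minimal Surfaces of Bounded Area]{Infinitely Many Closed Minimal
Surfaces of Bounded Area in Cusped Hyperbolic Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orientable cusped hyperbolic 3-manifold contains infinitely
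many closed embedded minimal surfaces whose areas lie below one explicit
constant. For the figure-eight knot complement the constant is $4\pi$. The
conclusion also holds for all but finitely many closed hyperbolic 3-manifolds of
volume below any given bound. No genericity or nondegeneracy is assumed. We
build a closed immersed minimal surface with only double curves, and use a
min-max argument to show that sums of areas of embedded minimal surfaces
accumulate at its area.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Closed minimal surfaces in hyperbolic 3-manifolds}
A \emph{cusped hyperbolic 3-manifold} is a complete noncompact hyperbolic
3-manifold $M$ of finite volume. All 3-manifolds in this paper are orientable,
and $|\Sigma|$ denotes the area of a surface $\Sigma$.

Huang and Wang (\cite{HW17}) proved that a closed incompressible surface of
genus at least two in $M$ is homotopic to an immersed least area surface (see
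also \cite{Rub87,CHMR17}). These surfaces need not be embedded, and the
figure-eight knot complement has no embedded ones (\cite{Thu80}). Collin,
Hauswirth, Mazet and Rosenberg (\cite{CHMR17}) found one closed embedded minimal
surface in every $M$ by min-max. Song (\cite{Son23}) then proved Yau's
conjecture for $M$: there are infinitely many. His argument, like that of
\cite{MN17}, uses min-max values which tend to infinity. It leaves open whether
only finitely many of the surfaces have area below any given bound.

Kapouleas (\cite{Kap11}) proposed a different approach to Yau's conjecture:
double one minimal surface, or desingularize an immersed one along its double
curves. This would give infinitely many surfaces of bounded area. Chu and Stern
(\cite{CS25}) carried out the doubling for \emph{generic} metrics on closed
3-manifolds, and Chu (\cite{Chu25}) obtained bounded area and arbitrary genus on
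3-spheres of \emph{positive Ricci curvature}. Neither result applies to a
hyperbolic metric. Such a metric is rigid, and we have no control on the Jacobi
fields of its min-max surfaces.

\subsection{Main result}
Every cusped hyperbolic 3-manifold contains a connected, orientable, noncompact,
properly embedded quasi-Fuchsian surface (see \S\ref{ss:qf}).

\begin{theorem}\label{main}
Let $M$ be a cusped hyperbolic 3-manifold and let $F$ be such a surface. Then
$M$ contains infinitely many closed connected embedded minimal surfaces of area
less than $4\pi|\chi(F)|$, with pairwise distinct areas. If $F$ separates, the
bound improves to $2\pi|\chi(F)|$.
\end{theorem}

In the figure-eight knot complement one can take for $F$ a separating
twice-punctured torus (\cite{Thu80}), and the bound is $4\pi$. The construction
survives Dehn filling:

\begin{cor}\label{main2}
For every $v$ there is $A(v)$ with the following property. All but finitely many
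hyperbolic 3-manifolds of volume at most $v$, closed or not, contain infinitely
many closed connected embedded minimal surfaces of area less than $A(v)$.
\end{cor}

Both statements come from a criterion which is valid for every smooth metric.

\begin{Def}\label{crossed}
A closed oriented immersed surface $V$ is \emph{crossed} if
\begin{enumerate}
\item every other normal graph over $V$ of small $C^{2,1/2}$ norm has larger
area;
\item $V$ is embedded except along $m\ge1$ circles of transverse double points,
and each circle has a neighborhood with coordinates $(p,q,s_0)$,
$s_0\in S^1=\R/2\pi\Z$, in which $V=\{pq=0\}$.
\end{enumerate}
\end{Def}

A crossed surface is minimal and stable, but it may carry a Jacobi field.

\begin{theorem}\label{criterion}
Let $N$ be a closed 3-manifold, and let $N_0$ be the complement of finitely many
(possibly zero) disjoint open solid tori. Fix a metric on $N_0$, and let $V$ be
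a crossed surface in its interior with $[V]=0$ in $H_2(N;\Z_2)$. For every
$\epsilon>0$ there is $G$ such that, for every extension of the metric to $N$,
there are closed connected embedded minimal surfaces $\Gamma_j\subset N$ with
$\chi(\Gamma_j)\ge-G$ and positive integers $n_j$ satisfying
\[
|V|-\epsilon<\sum_j n_j|\Gamma_j|<|V|.
\]
\end{theorem}

We do not prove that the $\Gamma_j$ converge to $V$, and we do not determine
their genus. Nor do we reach every closed hyperbolic 3-manifold, because
Theorem~\ref{criterion} does not allow triple points.

\subsection{Outline of the proof}
We join the ends of $F$ by tubes which wind many times around the cusps, as in
the topological constructions of \cite{FF98,CL99}. We then minimize area between
explicit barriers. If the tubes are suitably paired and have very different
sizes, the result is a crossed surface $V$.

Next we replace $\{pq=0\}$ by $\{pq+\xi=0\}$, where $\xi$ is a small
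trigonometric polynomial of degree at most $k$ on the double curve. This imitates Scherk's
surface. Families of this kind, and the use of the topology of spaces of
surfaces of bounded genus, appear in \cite{Chu25,CL24,CLW26}. All our surfaces
have area less than $|V|$. The main point is that their min-max value tends to
$|V|$ as $k\to\infty$.

To see this, we attach to any surface near $V$ a function on each double curve,
which records in which direction and by how much the crossing has been opened.
Its sign changes are bounded by the topology of the surface. The Sturm--Hurwitz
theorem and a degree argument then give, in each deformed family, a surface
whose functions have no Fourier modes below $k$. A calibration shows that such a
surface has area almost $|V|$.

\subsection{Organization}
In \S\ref{sec:prelim} we state the results that we quote. In \S\ref{sec:barrier}
we construct crossed surfaces, and in \S\ref{sec:calib} we calibrate them. In
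\S\ref{sec:trunc} we close up the cusps without creating new minimal surfaces of
bounded area and genus. The main results are proved in \S\ref{sec:proof}.

\section{Preliminary}\label{sec:prelim}

\subsection{Cusps and quasi-Fuchsian surfaces}\label{ss:qf}
We use the model $\Hy^3=\{z>0\}$ with metric $z^{-2}(dx^2+dy^2+dz^2)$. A cusp of
$M$ is the quotient of a horoball $\{z\ge1\}$ by a lattice of horizontal
translations. The mean curvature vector of a horosphere points upward, so $z$
has no local minimum on a minimal surface. An essential surface is
\emph{quasi-Fuchsian} if its group is geometrically finite and has no accidental
parabolics.

\begin{theorem}[\cite{CS84}; see \cite{CL99,MZ09}]
$M$ contains a connected, orientable, noncompact, properly embedded
quasi-Fuchsian surface $F$ of finite type.
\end{theorem}

\begin{theorem}[\cite{Rub87}, extending \cite{FHS83}]\label{ruberman}
The proper homotopy class of $F$ contains a least area surface. Every such
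surface is embedded, or double covers an embedded one-sided surface. Any two
have equal or disjoint images.
\end{theorem}

\subsection{Min-max with a genus bound}
Let $N$ be a closed Riemannian 3-manifold. A \emph{colored surface} is a compact
set $\Gamma\subset N$ of finite area, smoothly embedded outside finitely many
points, together with a partition of $N\setminus\Gamma$ into an open black set
$\Omega$ and an open white set. The two sides of $\Gamma$ are required to have
different colors at every regular point.

A \emph{family} $\{\Gamma_\xi\}$, parametrized by a closed manifold $\Xi$,
consists of colored surfaces with a bounded number of singular points. We
require continuity of the area, continuity in the Hausdorff topology, and smooth
convergence away from the singular points of the limit.

\begin{theorem}[Simon--Smith]\label{minmax}
Let $\{\Gamma_\xi\}$ be a family of genus at most $g$ with
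$\max|\Gamma_\xi|<A$. Put
\[
W=\inf_\phi\max_\xi|\phi_{1,\xi}(\Gamma_\xi)|,
\]
where $\phi_{\tau,\xi}$, $\tau\in[0,1]$, runs over the continuous families of
smooth isotopies, starting at the identity, such that
$|\phi_{\tau,\xi}(\Gamma_\xi)|<A$ for all $\tau,\xi$. If $W>0$, then
$W=\sum n_j|\Gamma_j|$ for positive integers $n_j$ and closed connected embedded
minimal surfaces with $\chi(\Gamma_j)\ge-2g$.
\end{theorem}

See \cite{CDL03,DP10,Ket19}, the appendix of \cite{CGK18} for several
parameters, and \cite{CL24} for this class of families. The theorem is usually
stated with $A=\infty$, and the bound $A$ requires no change in the proof.
Indeed, the class of competitors is used only twice: to pull tight a minimizing
sequence, and to extract an almost minimizing sequence. In both steps, the
isotopies applied to the $n$-th family raise area by at most $o(1)$ as
$n\to\infty$. Since $W<A$, they are admissible here. Regularity and the genus
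bound depend only on the almost minimizing sequence.

\section{Constructing Crossed Surfaces}\label{sec:barrier}

In each cusp met by $F$ we choose coordinates in which the lattice is generated
by $(\ell,0)$, which represents the slope of $F$, and by $\mathbf v=(x_0,h)$
with $h>0$. In this section distances and normals in a cusp are Euclidean.

\subsection{Arches}
For $y^-<y^+$, the \emph{arch} $\A(y^-,y^+)$ is the union of the two graphs
\[
y=y^\pm\mp\int_0^z\frac{\zeta^2\,d\zeta}{\sqrt{T^4-\zeta^4}},\qquad 0<z\le T,
\]
where the \emph{height} $T$ is the constant multiple of $y^+-y^-$ which makes
them meet. This is a parabolic catenoid, a smooth minimal surface. Concentric
arches foliate $\Hy^3$. The outer unit normal has vertical component $z^2/T^2$,
and the integral above is comparable to $z^3/T^2$. Above height $T/2$ the arch
is a graph $z=\phi(y)$ with $\phi''\le-c/T$.

\begin{lem}\label{graph}
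Let $\A$ be an arch or a plane $\{y=\mathrm{const}\}$. Let $\Sigma$ be a
properly embedded, two-sided, stable minimal surface in
$\{z>z_1/2\}/\langle(\ell,0)\rangle$, within distance $\epsilon$ of $\A$. If
$\epsilon/z_1$ is small, then over $\A\cap\{z\ge z_1\}$ the surface $\Sigma$ is
a finite union of normal graphs of functions $u$ with
\begin{equation}\label{schauder}
|\nabla^ju|\le C\epsilon z^{-j},\qquad j=0,1,2.
\end{equation}
If $\Sigma$ is part of a $\pi_1$-injective minimal surface in which the core
curves of these graphs are homotopic, there is at most one graph.
\end{lem}

\begin{proof}
Lift to $\Hy^3$ and rescale by $1/z$. By the curvature estimate of \cite{Sch83},
$\Sigma$ is locally a graph over $\A$, and Schauder estimates give
\eqref{schauder}. The sheets are ordered, so each is single valued. If there
were several, two of them would be joined by an annulus which leaves its
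boundary downward. This annulus lifts to $\Hy^3/\langle(\ell,0)\rangle$, where
$z$ would have an interior minimum on it.
\end{proof}

Let $M_F\cong F\times\R$ be the cover corresponding to $\pi_1(F)$, and let
$\mathcal C$ be the $1$-neighborhood of its convex core. We smooth the boundary
of $\mathcal C$ on a compact set, keeping it convex. High in each cusp the core
lies between two vertical planes, and $\mathcal C$ is bounded by two planes which
tilt away from it.

The least area surfaces of Theorem~\ref{ruberman} lift to embeddings in the
core. By Lemma~\ref{graph} their ends are bounded graphs $y=u(x,z)$ with uniform
estimates. With \cite{Sch83}, it follows that they form a compact set. Choose
$F^+$ and $F^-$ among them which maximize and minimize the volume of the part of
$\mathcal C$ below the surface. Co-orient $F^+$ upward and $F^-$ downward. Put
$\hF=F^+$ if $F$ separates $M$, and $\hF=F^+\sqcup F^-$ otherwise. Then:
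\begin{enumerate}
\item[(F1)] in $M_F$, no other least area surface lies on the closed positive
side of a component of $\hF$;
\item[(F2)] in $M$, a small positive push-off of $\hF$ is embedded, and it is
the co-oriented boundary of a region.
\end{enumerate}
The second property follows from Theorem~\ref{ruberman}.

On an end of $\hF$, the oscillation of $u(\cdot,z)$ is $O(1/z)$. By the maximum
principle $\max u(\cdot,z)$ is eventually monotone. So $u$ tends to a constant,
which we call the \emph{foot} of the end and regard as a point of $\R/h\Z$.

Disjoint ends have different feet. To see this, note that the flux of
$z^{-2}\nabla u/\sqrt{1+|\nabla u|^2}$ across an essential circle does not depend
on the circle and is $O(z^{-2})$, so it is zero. If $u_1>u_2$ had the same limit,
their fluxes across a regular level $\{u_1-u_2=\epsilon\}$ would differ.

Give each foot the sign of the $y$-component of the co-orientation. By (F2), the
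feet in a cusp form a cyclic sequence of $2n$ points with alternating signs. No
three of them coincide, and two coincide only if they come from the two sides of
one end.

\begin{lem}\label{pairing}
These points can be split into pairs $(y_i^-,y_i^+)$, $1\le i\le n$, of opposite
signs, so that no point of a pair $j>i$ is congruent to $(y_i^-+y_i^+)/2$ modulo
$h/2$.
\end{lem}

\begin{proof}
The $2n$ arcs between consecutive points have distinct midpoints, and no
midpoint is occupied by a point other than the ends of its arc. Suppose that the
antipode of every midpoint is occupied. Then the $2n$ points are distinct, and
the half-turn exchanges points with midpoints. But the half-turn shifts the
alternating cyclic sequence of these $4n$ objects by the even number $2n$, a
contradiction. So some consecutive pair can serve as the first pair. Remove it
and repeat.
\end{proof}

\subsection{Barriers}
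Lift each pair to $\R$ so that $y_i^-<y_i^+$ and both co-orientations point into
$(y_i^-,y_i^+)$. Let $\A_i=\A(y_i^-,y_i^+)$, of height $T_i$. We take a sequence
of such lifts for which, in every cusp,
\begin{equation}\label{scales}
T_1\to\infty,\qquad T_i^3/T_{i+1}^2\to0.
\end{equation}

For each component of $\hF$ take a copy of the part of $\mathcal C$ on its
positive side, and let $\mathcal C^+$ be the disjoint union. Above some height
$z_0$, each end of $\mathcal C^+$ is a wedge between an end of $\hF$ and a tilted
plane. Fix a large $R$, and then $z_1>z_0$, so that the vertical plane at
distance $R$ on the positive side of each foot is outside the wedge at height
$z_0$ and inside it at height $z_1$.

Cut the wedges at height $z_1$. For each pair, remove from its two wedges the
part under the arch $\A(y_i^-+R,y_i^+-R)$. Then join them by the part of
$\{z\ge z_1\}/\langle(\ell,0)\rangle$ which lies between the two ends of $\hF$,
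above $\A(y_i^-+R,y_i^+-R)$ and under $\A(y_i^--R,y_i^++R)$.

The result is a compact manifold $X\cong S\times[0,1]$ with a locally isometric
map to $M$, where $S$ is a closed oriented surface with $\chi(S)=\chi(\hF)$. Near
each boundary point, $X$ is an intersection of at most two mean convex domains.
By \cite{FHS83,HS88} it contains an embedded least area surface $V$ homotopic to
$S$. By the maximum principle $V$ lies in the interior.

The surface $V$ satisfies condition (1) of Definition~\ref{crossed}. Indeed, the
least area surfaces in a component of $X$ are disjoint and form a compact set.
Each has at most one Jacobi field up to scale, and that field has no zeros. By
the analytic implicit function theorem, a non-isolated one lies in the interior
of a foliation by least area surfaces. This is impossible for an outermost
non-isolated one, so all are isolated.

\begin{lem}\label{converge}
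Along the sequence, $V$ converges to $\hF$ smoothly on compact sets.
\end{lem}

\begin{proof}
Apply Lemma~\ref{graph} with $\epsilon=CR$. Above a fixed height, $V$ consists of
exactly one graph over each $\A_i$, which we call the $i$-th \emph{tube}. The
rest of $V$ lies in a fixed compact set and has bounded curvature. The outer
boundary of $X$ consists of pieces of $\hF$, and of pieces of arches whose lowest
points go to infinity. Comparison with it gives $|V|\le|\hF|+o(1)$. Hence every
subsequential limit is properly homotopic to $\hF$, has least area, and lies on
the closed positive side of $\hF$. By (F1) it equals $\hF$.
\end{proof}

\subsection{Self-intersections}

\begin{theorem}\label{tubed}
Far along the sequence, the immersion $V\to M$ is a crossed surface. It is
homologous mod $2$ to a union of cusp tori, and $|V|\le2\pi|\chi(\hF)|$.
\end{theorem}

\begin{proof}
The last two assertions follow from (F2) and the Gauss--Bonnet theorem. It
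remains to check condition (2).

In each cusp consider the finite subset of $\R/h\Z$ formed by the feet and by the
classes $(y_i^-+y_i^+)/2+\frac h2\Z$. Let $c_0>0$ be less than all distances
between distinct points of these sets. Fix $\epsilon\ll c_0$. Then fix a large
$z_2$ such that above height $z_2/2$ the ends of $\hF$ are within $\epsilon/2$ of
their feet. The constants $c,C$ below do not depend on $\epsilon$.

By Lemma~\ref{converge} and (F2), $V$ is eventually embedded below height $2z_2$.
At height $z_2/2$ it is within $\epsilon$ of the feet. Comparison with concentric
arches puts the $i$-th tube within $C\epsilon$ of $\A_i$. So it satisfies
\eqref{schauder} above height $z_2$. Let $\nu$ be the outer normal of a tube, with
vertical component $\nu_z$. We obtain:
\begin{enumerate}
\item[(a)] $\nu_z\ge c/z$ wherever $y$ is at least $c_0/3$ from both feet of the
tube.
\item[(b)] Below height $2T_i$, a tube $j>i$ consists of two \emph{legs}. They
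are within $C\epsilon$ of its feet and satisfy $|\nu_z|\le C\epsilon/z$. Here we
use \eqref{scales}.
\item[(c)] Two pieces of tubes which issue from different ends of $\hF$, and stay
within $c_0/2$ of the corresponding feet, are disjoint in $M$. Indeed, either
the feet are distinct, or the pieces lie on opposite sides of one embedded end.
\end{enumerate}

Consider the $i$-th tube. Two of its points have the same image in $M$ when they
differ by $n\mathbf v$ with $n\in\Z$. Below height $3T_i/4$, the function
$\langle\nu,\mathbf v\rangle$ is negative on one half of the tube and positive on
the other. Above height $2T_i/3$ the tube is a graph $z=\phi(y)+u(x,y)$, with
$|\nabla^ju|\le C\epsilon T_i^{-j}$, and this function is strictly concave in the
direction $\mathbf v$. Hence a line parallel to $\mathbf v$ meets the tube at
most twice. If it meets it twice, then $\langle\nu,\mathbf v\rangle$ has opposite
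signs at the two points.

At a double point, the mean of the two $y$-coordinates is within $C\epsilon$ of
$(y_i^-+y_i^+)/2$. This is clear below height $3T_i/4$. Above that height it
follows from $|\phi(y+nh)-\phi(y)|\le C\epsilon|n|/T_i$ and $\phi''\le-c/T_i$. By
(c), estimate (a) then applies at both points. So the two normals are neither
equal nor opposite, and the crossing is transverse.

The $i$-th tube meets the later tubes only in their legs. The legs are mutually
disjoint by (c). They cross the $i$-th tube transversally by (a), (b) and (c),
and they miss its double points by Lemma~\ref{pairing}. So $V$ has only
transverse double curves. It has at least one, because the tubes are much wider
than $h$. Along each curve the two sheets are distinguished and co-oriented,
which gives the coordinates $(p,q,s_0)$.
\end{proof}

\section{Calibrating a Crossed Surface}\label{sec:calib}

Let $N$, $N_0$ and $V$ be as in Theorem~\ref{criterion}. Since $[V]=0$, the set
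$N\setminus V$ has a checkerboard coloring. We call its black part $\Omega_0$,
and we may assume that $\Omega_0=\{pq>0\}$ near the double curves. All constants
in this section depend only on the metric of $N_0$. To simplify the notation we
take the domain of $V$ to be connected. Otherwise one uses a separate function
$\varphi$ for each component, and $t$ and $\lambda$ below become vectors.

\subsection{Reference surfaces}
A Jacobi field of $V$ is dealt with by letting $V$ move. Take a small ball which
meets $V$ in an embedded disk through its center. Let $\varphi\ge0$ be a smooth
function supported in the ball and positive at the center. Co-orient $V$ so that
the normal points from black to white in the ball. Let $J=-\Delta-\Lambda\ge0$ be
the Jacobi operator, where $\Lambda=|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)$.

The map $(u,\lambda)\mapsto(Ju-\lambda\varphi,\int\varphi u)$ has index zero. It
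is injective: an element of its kernel satisfies $\int uJu=0$, and a nonzero
Jacobi field has a sign. So for small $t$ the implicit function theorem gives
normal graphs $V_t$, with black sets $\Omega_t$, such that
\[
H_{V_t}=\lambda(t)\varphi,\qquad
\int_{\Omega_t}\varphi-\int_{\Omega_0}\varphi=t .
\]
Here $\lambda(0)=0$, and $|V_t|>|V|$ for $t\ne0$. The constructions below depend
continuously on $t$, with uniform constants.

Near a double curve of $V_t$, choose $(p,q,s_0)$ so that the levels of $s_0$ are
orthogonal to the curve. Let $\nu_1,\nu_2$ be the normals of the sheets $\{q=0\}$
and $\{p=0\}$. Then $ds_0(\nu_1)/dq(\nu_1)=p\,h_1(p,s_0)$ and
$ds_0(\nu_2)/dp(\nu_2)=q\,h_2(q,s_0)$ for smooth functions $h_1,h_2$. Put
\[
s=s_0-pq\,\frac{p^2h_1+q^2h_2}{p^2+q^2}.
\]
This function is smooth off the curve, and $ds(\nu_j)=0$ on the $j$-th sheet. It
is $C^{1,1}$, and so is its derivative along any smooth vector field tangent to
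the curve. We call the levels of $s$ \emph{slices}.

\subsection{The calibration}
We use Fermi coordinates $(x,w)$ on the normal bundle of the immersion $V_t$,
where $w$ is the signed distance. Let $D\subset V_t$ be a disk, away from the
double curves, which contains the projection of the support of $\varphi$. The
next lemma adapts to our slices the familiar area-decreasing retraction onto a
stable surface (compare \cite{MR10}).

\begin{lem}\label{form}
Let $0<\varepsilon\le1$. For small $t$ there is a Lipschitz $2$-form $\omega$ near
the zero section such that:
\begin{enumerate}
\item $\omega$ restricts to the area form of $V_t$, and $|\omega|\le1-cw^2$;
\item $d\omega=(\lambda\varphi+E)\,d\mathrm{vol}$, where $E$ is supported over $D$
and $|E|\le C\varepsilon|w|$;
\item over $D$, the vector field dual to $\omega$ is within $Cw^2$ of the unit
normal of the levels of $w/f$, for a function $f\ge1$ on $V_t$;
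\item near each of the $2m$ circles of double points, $\omega=dP\wedge ds$, with
$P$ smooth and zero on the circle.
\end{enumerate}
The constant $C$ and the $C^3$ bound of $f$ do not depend on $\varepsilon$.
\end{lem}

\begin{proof}
For a vector field $Y$ on $V_t$, let $\pi(x,w)$ be the image of $x$ under the flow
of $Y$ at time $-w^2/2$. The form $\pi^*dA$ is closed, and
\begin{equation}\label{expand}
\log|\pi^*dA|=-Hw+\tfrac12w^2\big(\Lambda+|Y|^2-\Div Y\big)+O(w^3).
\end{equation}
Let $f$ be the first eigenfunction of $J+\varepsilon\varphi$ on $V$, with
$\min f=1$. Its eigenvalue $\mu_0$ is positive. Take $Y=-\nabla\log f$. At $t=0$
the bracket in \eqref{expand} equals $\varepsilon\varphi-\mu_0$. Therefore
\[
\omega=\exp\big(H(x)w-\tfrac12\varepsilon\varphi(x)w^2\big)\,\pi^*dA
\]
satisfies (1), (2) and (3) when $t$ and $w$ are small.

To obtain (4) we modify $\pi$ near each circle. This keeps $\omega$ closed there,
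so only (1) must be checked. Choose coordinates $(x_1,x_2)$ on $V_t$ in which the
circle is $\{x_1=0\}$, $x_2=s$ and $dA=dx_1\wedge dx_2$. Off the zero section
write $s=x_2+g$. By the properties of $s$, we have $|g|+|\partial_2g|\le Cw^2$ and
$|\nabla g|\le C|w|$.

Let $K$ be large and $\rho\ll1/K$. Take a function $\zeta(x_1)$, supported in a
fixed interval, with $|\zeta|\le3\rho$, $\zeta'\ge-C\rho$, and $\zeta'=1$ on
$[-2\rho,2\rho]$. Replace $Y$ by $Y+K\zeta\partial_1$. By \eqref{expand}, (1)
persists if $\rho$ is small. Write the new map as $\pi=(x_1+g_1,x_2+g_2)$, and
replace $g_2$ by
\[
\tilde g=g_2+\chi(x_1/\rho)(g-g_2),
\]
where $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. For $|x_1|\le2\rho$ and
small $w$ we have
\begin{gather*}
\partial_1g_1=-\tfrac12Kw^2+O(w^2),\qquad
|\partial_2g_1|+|\partial_2\tilde g|=O(w^2),\\
|\partial_wg_1|+|\nabla\tilde g|=O(|w|),
\end{gather*}
with constants independent of $K$ and $\rho$. So the norm of
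$d(x_1+g_1)\wedge d(x_2+\tilde g)$ is at most $1-(K/2-C)w^2$. This gives (1) for
large $K$, and (4) holds with $P=x_1+g_1$.
\end{proof}

Near a double curve, the two sheets now carry forms $\pm dP_1\wedge ds$ and
$\pm dP_2\wedge ds$. On the curve, $\nabla P_1$ and $\nabla P_2$ have equal length,
are normal to the curve, and are tangent to their sheets. Choose their signs so
that they span a black wedge, of angle $\theta(s)$. For a small constant $r_0$
put
\[
a=r_0\cos^2\tfrac\theta2,\quad b=r_0\sin^2\tfrac\theta2,\quad
\alpha=\frac{P_1+P_2}{2a},\quad\beta=\frac{P_1-P_2}{2b}.
\]
Let $Q_r=[-r,r]^2$. Then $(\alpha,\beta,s)$ are coordinates on a \emph{box}
$Q_3\times S^1$. In each slice, $V_t$ consists of two curves through the origin
which are $10^{-3}$-close to the diagonals in $C^1$. The left and right wedges are
black. Since $a$ and $b$ depend only on $s$, Lemma~\ref{form} gives
\begin{equation}\label{four}
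|(\pm a\,d\alpha\pm b\,d\beta)\wedge ds|\le1-c\dist(\cdot,V_t)^2 .
\end{equation}

\subsection{A lower bound for area}
We say that a colored surface $\Gamma$ is \emph{near $V$} if
\[
|\Gamma|\le|V|\qquad\text{and}\qquad
\Vol\big((\Omega\triangle\Omega_0)\cap N_0\big)\le\delta .
\]
The constant $\delta>0$ will be decreased finitely many times. For such a surface
we always take $t=\int_\Omega\varphi-\int_{\Omega_0}\varphi$, and we use the boxes
of $V_t$.

In each box, for almost every $(r,s)\in[1,2]\times S^1$, the surface $\Gamma$ is
smooth along $Q_r\times\{s\}$ and transverse to it and to its sides. Let $\gamma$
be the intersection. Let $\mu^+_r(s)$ be the measure of the set of $\beta$ for
which the horizontal segment $[-r,r]\times\{\beta\}$ is entirely black. Let
$\mu_r^-(s)$ be the corresponding measure of entirely white vertical segments.
Define
\begin{align*}
B_r(s)&=b\cdot(\text{black length on the vertical sides of }Q_r)\\
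&\quad+a\cdot(\text{white length on the horizontal sides of }Q_r),\\
e_r(s)&=\int_\gamma\big(a|d\alpha|+b|d\beta|\big)-B_r(s)
+2b\mu_r^+(s)+2a\mu_r^-(s).
\end{align*}
The integral counts the crossings of $\gamma$ with vertical and horizontal
segments. A horizontal segment which is not entirely black has at least as many
crossings as black endpoints. It has at least two more if its white part is
disconnected. The same holds for vertical segments with the colors exchanged.
Hence $e_r\ge0$, and
\begin{equation}\label{crofton}
\parbox{0.8\textwidth}{the horizontal segments with disconnected white part, and
the vertical segments with disconnected black part, have measure at most
$Ce_r(s)$.}
\end{equation}

\begin{pro}\label{lower}
If $\Gamma$ is near $V$, then for almost every $r\in[1,2]$
\[
|\Gamma|\ge|V_t|+c\int_{\Gamma\cap N_0}\dist(\cdot,V_t)^2
+\sum_{\text{boxes}}\int_{S^1}\big(e_r-2b\mu_r^+-2a\mu_r^-\big)\,ds .
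\]
\end{pro}

\begin{proof}
Let $N^r$ be the complement of the boxes $Q_r\times S^1$. We define a Lipschitz
$2$-form $\Theta$ on $N^1$. Near $V_t$ it is $\pm\omega$, with the sign that gives
the area form of $\partial\Omega_t$. On $(Q_2\setminus Q_1)\times S^1$, oriented
by $d\alpha\wedge d\beta\wedge ds$, it is
\[
-\big(\varsigma(\beta)\,a\,d\alpha+\varsigma(\alpha)\,b\,d\beta\big)\wedge ds,
\]
where $\varsigma:\R\to[-1,1]$ is smooth and equals the sign function outside
$[-\frac1{10},\frac1{10}]$. The two definitions agree near $V_t$. Cutting off
elsewhere, we arrange that $\Theta$ is supported in $N_0$ and satisfies
$|\Theta|\le1-c\dist(\cdot,V_t)^2$ there.

Let $Z$ be the dual vector field and $\nu$ the outer normal of $\Omega$. Put
\[
\E=\int_{\Gamma\cap N^r}\big(1-\langle Z,\nu\rangle\big)
+c\int_{\Gamma\setminus N^r}\dist(\cdot,V_t)^2
\ \ge\ c\int_{\Gamma\cap N_0}\dist(\cdot,V_t)^2 .
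\]
Apply Stokes' theorem to $\Omega\cap N^r$. Up to a constant, the term from the
boundary of a box is $\int B_r\,ds$. Inside the boxes use \eqref{four} and the
co-area formula. For $V_t$ the same computation is an equality, with
$e_r=\mu_r^\pm=0$. Subtracting, we get
\begin{equation}\label{stokes}
|\Gamma|-|V_t|\ge\E+\sum\int\big(e_r-2b\mu_r^+-2a\mu_r^-\big)ds
+\int_{N^r}(1_\Omega-1_{\Omega_t})\,d\Theta .
\end{equation}
It suffices to bound the last integral by $\E/2$ in absolute value.

Fix a small $\eta$, and let $U=\{x\in D,\ |w|<\eta f\}$. Put
\[
I=\int_{U\cap(\Omega\triangle\Omega_t)}|w|,\qquad
v=\Vol\big((\Omega\triangle\Omega_t)\cap N_0\cap\{\dist(\cdot,V_t)\ge\eta\}\big).
\]
Both are $O(\delta)$. By the choice of $t$, the term $\lambda\varphi$ in $d\Theta$
contributes nothing. So the last integral in \eqref{stokes} is bounded by
$C\varepsilon I+C'v$. Here and below, $C$ does not depend on $\varepsilon$ or
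$\eta$, while $C'$ may. The relative isoperimetric inequality gives
$v^{2/3}\le C'\E$, and therefore $v\le C'\delta^{1/3}\E$.

To estimate $I$, use the coordinates $(x,\hat w)$ on $U$, where $\hat w=w/f$, and
put $u(x)=\int(1_\Omega-1_{\Omega_t})\,d\hat w$. Let $n$ be the unit normal of the
levels of $\hat w$. By parts (1) and (3) of Lemma~\ref{form},
$|\nu-n|^2\le5(1-\langle Z,\nu\rangle)$ if $\eta$ is small. Hence
\[
\int_D|Du|\le C\int_{\Gamma\cap U}|\nu-n|\le C\sqrt\E .
\]
The choice of $t$ gives $|\int_D\varphi fu|\le C(I+v)$. By the
Sobolev--Poincar\'e inequality in dimension two,
$\int u^2\le C\E+C(I+v)^2$.

On a fiber of $U$ on which black lies below white, the integral of $|\hat w|$
over $\Omega\triangle\Omega_t$ equals $u^2/2$. Almost every other fiber contains a
point of $\Gamma$ with $\langle\nu,\partial_w\rangle<0$, so these fibers have
measure at most $C\E$. Thus $I\le C\E+C(I+v)^2$, and $I\le C\E+v$ for small
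$\delta$. We conclude by choosing first $\varepsilon$, then $\eta$, and then
$\delta$ small enough.
\end{proof}

\section{Truncating the Cusps}\label{sec:trunc}

Write each cusp of $M$ as $T\times[0,\infty)$, with metric
$d\tau^2+e^{-2\tau}g_T$. Fix a smooth, convex, strictly decreasing function
$\phi_0$ which equals $e^{-\tau}$ for $\tau\le0$, has a positive limit, and has
bounded derivatives of all orders for $\tau\ge0$. For $L<L'$, use on
$T\times[0,L']$ the metric
\[
d\tau^2+\phi(\tau)^2g_T,\qquad \phi(\tau)=e^{-L}\phi_0(\tau-L).
\]
It is nonpositively curved, and it is hyperbolic for $\tau\le L$. Beyond $L'$ we
close the end with a solid torus, by shrinking the closed geodesics of a fixed
slope so that the area of the flat level tori keeps strictly decreasing. This
construction is from \cite{CHMR17}. It gives metrics $g_{L,L'}$ on a fixed closed
manifold $N$.

The next statement is a bounded genus version of the maximum principles of
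\cite{CHMR17,MR20}.

\begin{pro}\label{confine}
Let $A$ and $G$ be given. If $L$ is large, and $L'$ is large in terms of $L$, then
every closed connected embedded minimal surface $\Gamma\subset(N,g_{L,L'})$ with
$|\Gamma|\le A$ and $\chi(\Gamma)\ge-G$ avoids $\{\tau\ge L\}$.
\end{pro}

\begin{proof}
By the maximum principle, $\tau$ has no local minimum on $\Gamma$. So $\Gamma$ is
not contained in an end. By the monotonicity formula we can choose $L'$ so large
that $\Gamma$ cannot reach $\{\tau=L'-1\}$. The Gauss equation then gives
$\int_\Gamma|\mathrm{II}|^2\le4\pi G$.

Suppose that the statement fails for surfaces $\Gamma_j$ with $L_j\to\infty$. Let
$\tau_j\ge L_j$ be the maximum of $\tau$ on $\Gamma_j$ in some fixed cusp.
Translate $\tau_j$ to $0$ and rescale by $1/\phi(\tau_j)\to\infty$. The metrics
converge to the flat metric of $T\times\R$, and $\Gamma_j$ has maximal height $0$.

By $\epsilon$-regularity (\cite{CS85}), a subsequence converges to a minimal
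lamination outside a finite set $\mathcal S$. The lamination satisfies
$|\mathrm{II}|\le C/\dist(\cdot,\mathcal S)$ near $\mathcal S$, so it extends
across $\mathcal S$ by \cite{MPR16}. Its leaves are complete and have finite total
curvature, so they are parabolic by Huber's theorem. On each leaf the height is
harmonic and nonpositive. Hence all leaves are horizontal.

Choose a height $h_0\in(-2,-1)$ which is not the height of a point of
$\mathcal S$. Let $T'$ be $T$ minus small disks around the projection of
$\mathcal S$. For large $j$, the surface $\Gamma_j$ is locally a graph of slope
$o(1)$ over $T'$ at all heights above $-3$, and over all of $T$ at heights near
$h_0$. Since $\Gamma_j$ is connected, it has a sheet at height $h_0$.

Continue this sheet along a fixed loop in $T'$. Its height changes by $o(1)$, and
the finite number of sheets above it does not change. So it returns to itself. It
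therefore closes up to a torus near height $h_0$. This torus must be all of
$\Gamma_j$, a contradiction.
\end{proof}

\section{Proof of Main results}\label{sec:proof}

We return to the setting of \S\ref{sec:calib}. As $\delta\to0$, surfaces near $V$
converge to $V$ as varifolds. This follows from lower semicontinuity of perimeter
and Reshetnyak's theorem. In particular, their area outside any fixed
neighborhood of $V$ tends to zero.

Let $\Omega^s\subset Q_2$ be the black part of a slice. For slices transverse to
$\Gamma$,
\begin{equation}\label{slab}
|\Omega^s\triangle\Omega^{s'}|\le C\,\big|\Gamma\cap(Q_2\times[s,s'])\big| .
\end{equation}
The right side is at most $C|s-s'|+o(1)$. It follows that
$|\Omega^s\triangle\Omega_t^s|\to0$ uniformly over these slices. Hence also
$\mu_r^\pm\to0$ uniformly.

\subsection{The opening functions}
Put $\sigma(s)=1$ if a black path in $Q_1\times\{s\}$ joins the two vertical
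sides. Put $\sigma(s)=-1$ if a white path joins the two horizontal sides. These
cases exclude each other, and otherwise we put $\sigma(s)=0$. Let
\[
\mathcal R=\{0.8\le|\alpha|\le0.9,\ 0.1\le\beta\le0.2\}.
\]

\begin{lem}\label{bridge}
There is $\epsilon_0>0$ such that the following holds for small $\delta$. Suppose
that $\Gamma$ is near $V$ and $e_r(s)<\epsilon_0$. Then $\sigma(s)\ne0$. If
$\sigma(s)=1$, then $\mu_r^-(s)=0$, and one component of
$\Omega^s\cap([-1,1]\times[-\frac12,\frac12])$ contains $99\%$ of $\mathcal R$. The
same holds for $\sigma(s)=-1$, with colors and coordinates exchanged.
\end{lem}

\begin{proof}
Call a horizontal or vertical segment of $Q_r$ \emph{regular} if it is not one of
those in \eqref{crofton}, and its black part differs from $\{|\alpha|>|\beta|\}$
by length less than $0.01$. For small $\epsilon_0$ and $\delta$, the other
segments have measure less than $10^{-4}$.

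Choose regular vertical segments within $0.01$ of $\alpha=\pm0.3$, and regular
horizontal segments within $0.01$ of $\beta=\pm0.4$. They bound a rectangle. Its
boundary is white except for one black interval on each vertical side. So inside
the rectangle, either the two black arcs are joined or the two white arcs are
joined.

In the first case, consider a regular horizontal segment with
$\beta\in[0.1,0.2]$. It is black for $|\alpha|\ge0.22$, so it meets both black
intervals. This gives $\sigma=1$ and the statement about $\mathcal R$. An entirely
white vertical segment would meet this horizontal segment in $\{|\alpha|<0.22\}$,
and so would force $\sigma=-1$. Hence $\mu_r^-=0$. The second case is handled in
the same way, with vertical segments.
\end{proof}

We decrease $\delta$ so that $2b\mu_r^++2a\mu_r^-\le\epsilon_0/(2m)$. Let
$\vartheta\le1$ be a continuous function which equals $1$ on $[0,\epsilon_0/2]$, is
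positive on $[0,\epsilon_0)$, and vanishes afterwards. Fix an integer $k\ge1$. For
the $i$-th box define the \emph{opening function}
\[
\psi_i(s)=\sigma(s)\int_1^2\vartheta(e_r(s))
\Big(\mu_r^+(s)+\mu_r^-(s)+\frac1k\Big)\,dr .
\]

Proposition~\ref{lower} and the inequality $|\Gamma|\le|V_t|$ give
$\int e_r\,ds\le\pi\epsilon_0$. So $\psi_i\ne0$ in $L^1(S^1)$.

In a family of surfaces near $V$, the function $\psi_i$ varies continuously in
$L^1$. Indeed, for almost every $(r,s)$ the curve $\gamma$ varies continuously in
$C^1$ at a given parameter, so $e_r(s)$ and $\mu_r^\pm(s)$ are continuous there.
The conditions $\sigma=\pm1$ are open, and dominated convergence applies.

We call a surface near $V$ \emph{$k$-balanced} if every $\psi_i$ is orthogonal to
all trigonometric polynomials of degree less than $k$.

\begin{pro}\label{balanced}
If $\Gamma_k$ is $k$-balanced and $k\to\infty$, then $|\Gamma_k|\to|V|$, and the
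black sets converge to $\Omega_0$ in $L^1(N_0)$.
\end{pro}

\begin{proof}
In a given box put $M^\pm(s)=\int_1^2\vartheta(e_r)\mu_r^\pm\,dr$. By
Lemma~\ref{bridge}, $\psi_i=M^+-M^-+O(1/k)$. Let $K_k\ge0$ be the Fej\'er kernel
of degree $k-1$, with integral one. Then $K_k*\psi_i=0$, so
\begin{equation}\label{fejer}
K_k*M^+-K_k*M^-=O(1/k).
\end{equation}

Consider a black horizontal segment counted by $M^+(s)$ and a white vertical
segment counted by $M^-(s')$. By the proof of Lemma~\ref{bridge}, both pass
through $Q_{1/2}$. They therefore cross, at a point of
$\Omega^s\triangle\Omega^{s'}$. Hence
$M^+(s)M^-(s')\le|\Omega^s\triangle\Omega^{s'}|$. By \eqref{slab},
\[
\int_{S^1}(K_k*M^+)(K_k*M^-)\le C|V|\int_{-\pi}^{\pi}|u|\,(K_k*K_k)(u)\,du
\longrightarrow0 .
\]
Together with \eqref{fejer}, this gives $K_k*M^\pm\to0$ in $L^2$. So
$\int M^\pm\to0$.

The integrand $e_r-2b\mu_r^+-2a\mu_r^-$ can be negative only where
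$\vartheta(e_r)=1$. Integrating Proposition~\ref{lower} over $r$, we find
\[
|V|\ge|\Gamma_k|\ge|V_t|+c\int_{\Gamma_k\cap N_0}\dist(\cdot,V_t)^2-o(1).
\]
Since $|V_t|>|V|$ for $t\ne0$, it follows that $t\to0$ and $|\Gamma_k|\to|V|$. It
also follows that every $L^1(N_0)$ limit of the black sets is a union of
components of $N_0\setminus V$. We may assume that $\delta$ is less than the
volume of each component. The limit is then $\Omega_0$.
\end{proof}

\subsection{Counting handles}
Homology is taken with $\Z_2$ coefficients. Let $\B\subset\Omega_t$ be the
complement of a thin open collar. We choose it to contain the black components of
$N\setminus N_0$, and to meet each $Q_1\times S^1$ in
$\{|\alpha|\ge\frac34,\ |\beta|\le\frac12\}$. A \emph{black plate} is a rectangle
$[-\frac34,\frac34]\times[-\frac12,\frac12]\times\{s\}$ in a box. Define $\W$ and
white plates symmetrically.

Suppose that we attach $n$ black plates to $\B$, at least one in each box. The
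result has first Betti number $b_*+n$, for a constant $b_*$.

\begin{pro}\label{sturm}
Let $\Gamma$ be $k$-balanced, with $b_1(\Omega)\le b_*+km$. Then every $\psi_i$ has
a nonzero Fourier coefficient of degree $k$.
\end{pro}

\begin{proof}
A function with exactly $2j$ essential sign changes on the circle has the same
sign as some trigonometric polynomial of degree $j$. This is the Sturm--Hurwitz
argument, and it shows that each $\psi_i$ has at least $2k$ sign changes. If the
conclusion fails, one of them has at least $2k+2$.

We can then choose finitely many slices to which Lemma~\ref{bridge} applies, so
that $\sigma$ alternates in each box and exactly $km+1$ slices have $\sigma=1$.
Attach the corresponding plates to $\B$ and $\W$. This gives disjoint compact sets
$\widehat\B$ and $\widehat\W$, with $b_1(\widehat\B)=b_*+km+1$.

The inclusion $\widehat\B\subset N\setminus\widehat\W$ is a homotopy equivalence.
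Indeed, $N\setminus\W$ retracts to $\B$ with its two wedges joined along each
double curve. The white plates cut this junction into bands, and each band
contains exactly one black plate.

We claim that every class in $H_1(\widehat\B)$ is represented in
$\Omega\cap\widehat\B$. In each component of $\B\cap N_0$, the surface $\Gamma$ has
small area and $\Omega$ has almost full volume. By the relative isoperimetric
inequality, the part of $\Omega$ there has a \emph{main component} of almost full
volume. Given a fixed loop, most of its parallel copies in a solid torus around it
miss $\Gamma$, so most of them lie in the main component.

Apply this first to finitely many generating loops, and note that
$H_1(\B\cap N_0)\to H_1(\B)$ is onto. We see that the main components carry
$H_1(\B)$. Apply it next to the circles $\{x\}\times S^1$ with $x\in\mathcal R$.
For $99\%$ of these $x$ the circle lies in a main component. By
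Lemma~\ref{bridge}, each black plate is then crossed by a path in
$\Omega\cap\widehat\B$ with both ends in main components. This proves the claim.
The smallness of $\delta$ used here does not depend on $k$. The same claim holds
for white.

Now let $c\subset\Omega\cap\widehat\B$ be a cycle which bounds a chain $E$ in
$\Omega$. Under the duality
$H_2(N,N\setminus\widehat\W)\cong H^1(\widehat\W)$, the class of $E$ is given by
intersection numbers with cycles of $\widehat\W$. These cycles can be chosen
white, so the class is zero. Hence $c$ vanishes in
$H_1(N\setminus\widehat\W)=H_1(\widehat\B)$. It follows that
$b_1(\Omega)\ge b_1(\widehat\B)$, a contradiction.
\end{proof}

\subsection{The family}
Let $S^{2k}$ be the unit sphere, for the $L^2$ norm, in the space of trigonometric
polynomials of degree at most $k$. Let $\Xi=(S^{2k})^m$. Fix a cutoff function
$\chi(p,q)\ge0$ which equals $1$ near the origin and whose support lies inside the
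boxes $Q_1\times S^1$ of $V$.

For $\xi\in\Xi$ and a small $\epsilon>0$, let $\Gamma_\xi$ agree with $V$ outside
the boxes. In the $i$-th box let it be the zero set of
\[
pq+\epsilon\,\chi(p,q)\,\xi_i(s),
\]
and color black the set where this function is positive. The surface $\Gamma_\xi$
is smooth except at the at most $2km$ zeros of the $\xi_i$ on the double curves.

\begin{lem}\label{family}
For small $\epsilon$, depending on $k$, the $\Gamma_\xi$ form a family of surfaces
near $V$. Their genus is bounded in terms of $k$ and $V$, and:
\begin{enumerate}
\item $\max|\Gamma_\xi|<|V|$;
\item the black set of $\Gamma_\xi$ has first Betti number at most $b_*+km$;
\item the opening functions of $\Gamma_\xi$ satisfy $\int\psi_i\xi_i>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the coordinates $(p,q,s)$, in which the metric is Lipschitz. Let $\mathbf t$
and $dl$ be the Euclidean unit tangent and length element of a slice of
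$\Gamma_\xi$. The area element is at most
\[
\Big(|\mathbf t\wedge\partial_s|+\frac{C\epsilon|\xi_i'|}{\sqrt{p^2+q^2}}\Big)
\,dl\,ds .
\]
For $V$ it equals the first term.

Fix $s$, and put $\kappa=(\epsilon|\xi_i(s)|)^{1/2}$. In the disk of radius
$R\kappa$, the slice consists of two convex arcs which cut two corners of the
cross. For the first term this saves at least $c\kappa$, where $c$ does not depend
on the large constant $R$. Outside the disk, the slice consists of four graphs
such as $q=\pm\kappa^2\chi/p$. They cost at most
$C\kappa/R+C\kappa^2|\log\kappa|$. So the net saving is at least $c\kappa/2$.

The second term contributes at most
$C\epsilon|\xi_i'|\,|\log\kappa|\le C\epsilon|\xi_i'|\kappa^{-1/2}$. Therefore
\[
|\Gamma_\xi|-|V|\le\sum_i\Big(-\tfrac c2\,\epsilon^{1/2}\!\int|\xi_i|^{1/2}
+C\epsilon^{3/4}\!\int|\xi_i'|\,|\xi_i|^{-1/4}\Big).
\]
On $S^{2k}$ the first integral is bounded below. The second is bounded above,
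because $|\xi_i|$ has at most $4k$ intervals of monotonicity. This proves (1). The
same estimate shows that the area over a short interval of $s$ is uniformly small.
So the area is continuous in $\xi$. The other conditions on a family, and the
genus bound, are clear.

Up to homotopy, the black set is $\B$ with one band attached for each component of
each set $\{\xi_i>0\}$. There are at most $k$ bands in each box. A band is a
$1$-cell, or a $1$-cell and a $2$-cell if $\xi_i>0$ everywhere. Adding $1$-cells
cannot decrease $b_1$, and adding $2$-cells cannot increase it. This proves (2).

Finally, for small $\epsilon$ we have $t=0$, $e_r<\epsilon_0$ and
$\sigma=\operatorname{sign}\xi_i$ almost everywhere. This gives (3).
\end{proof}

\subsection{Completing the proof}

\begin{proof}[\bf Proof of Theorem~\ref{criterion}]
Let $\epsilon>0$ be given; we may assume $\epsilon<|V|$. By
Proposition~\ref{balanced} there is $k$, independent of the extension of the
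metric, such that every $k$-balanced surface satisfies
\begin{equation}\label{final}
|\Gamma|\ge|V|-\epsilon/2,\qquad
\Vol\big((\Omega\triangle\Omega_0)\cap N_0\big)\le\delta/2 .
\end{equation}
Apply Theorem~\ref{minmax} to the family of Lemma~\ref{family}, with $A=|V|$. Then
$W<|V|$, and it suffices to show that $W\ge|V|-\epsilon/2$.

Let $\phi$ be an admissible family of isotopies, and put
$\Gamma_{\tau,\xi}=\phi_{\tau,\xi}(\Gamma_\xi)$. All these surfaces have area less
than $|V|$ and satisfy part (2) of Lemma~\ref{family}.

On the compact set where $\Gamma_{\tau,\xi}$ is near $V$, define a continuous map
$\Psi$ to $\R^{2km}$. Its components are the Fourier coefficients of the $\psi_i$
of degree less than $k$, together with the coefficients of $\sin ks$. A zero of
$\Psi$ gives a $k$-balanced surface. By \eqref{final}, the zeros lie in the
interior of the domain of $\Psi$, relative to $[0,1]\times\Xi$. By
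Proposition~\ref{sturm}, the coefficients of $\cos ks$ do not vanish at any zero.
So the set $\mathcal Z$ of zeros at which all of them are positive is compact, and
it has a neighborhood which contains no other zeros.

At $\tau=0$, project each $\psi_i$ to the polynomials of degree at most $k$ and
normalize. By part (3) of Lemma~\ref{family}, this gives a map $\Xi\to\Xi$ which
is homotopic to the identity. The preimage of $(\cos ks,\dots,\cos ks)/\sqrt\pi$ is
$\mathcal Z\cap\{\tau=0\}$. Since $\dim\Xi=2km$, the map $\Psi(0,\cdot)$ has mod
$2$ degree one near that set. By homotopy invariance, $\mathcal Z$ meets
$\{\tau=1\}$. So some $\Gamma_{1,\xi}$ is $k$-balanced, and by \eqref{final} its
area is at least $|V|-\epsilon/2$.
\end{proof}

\begin{cor}\label{hyp}
Let $M$ be a complete hyperbolic 3-manifold of finite volume. Suppose that it
contains a crossed surface $V$ which is homologous mod $2$ to a possibly empty
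union of cusp tori. Then the areas of the closed connected embedded minimal
surfaces of $M$ take infinitely many values below $|V|$.
\end{cor}

\begin{proof}
If $M$ is closed, put $N=N_0=M$. Otherwise let $N$ be as in \S\ref{sec:trunc}, and
let $N_0$ be $M$ with its cusps cut off above $V$. Then $[V]=0$ in $N$. Given
$\epsilon$, take $G$ from Theorem~\ref{criterion}. In the cusped case, extend the
metric by the metric $g_{L,L'}$ which Proposition~\ref{confine} gives for $G$ and
$A=|V|$. The surfaces $\Gamma_j$ then lie in the hyperbolic part, so they are
minimal in $M$.

If there were only finitely many areas below $|V|$, there would be only finitely
many sums $\sum n_j|\Gamma_j|$ below $|V|$. This is impossible, because $\epsilon$
is arbitrary.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Combine Theorem~\ref{tubed} and Corollary~\ref{hyp}.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{main2}]
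Suppose not. Then there are distinct manifolds $M_j$ of volume at most $v$ such
that $M_j$ has only finitely many closed connected embedded minimal surfaces of
area less than $j$. By the J{\o}rgensen--Thurston theorem (\cite{Thu80}), a
subsequence consists of Dehn fillings of one cusped manifold $M$, with metrics
converging smoothly on compact sets.

Let $V\subset M$ be the surface of Theorem~\ref{tubed}. For each component, apply
the Lyapunov--Schmidt reduction along its first eigenfunction. This gives a reduced
area function of one variable, with a strict minimum at $0$. The reduced functions
for $M_j$ are real analytic and converge to it, so they have strict local minima
tending to $0$. The corresponding surfaces $V_j\subset M_j$ converge smoothly to
$V$ and satisfy condition (1) of Definition~\ref{crossed}. Condition (2) is open,
and the homological condition is inherited. Corollary~\ref{hyp} now gives a
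contradiction for large $j$.
\end{proof}

\end{document}
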